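\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\NK}{\mathrm{NK}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tY}{\widetilde Y}
\DeclareMathOperator{\Roots}{Roots}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hol}{Hol}

\begin{document}

\title[Normal $K3$ surfaces and smooth spheres]{On normal $K3$ surfaces and smooth configurations of spheres}
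\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $ADE$ configuration of smoothly embedded $(-2)$-spheres in the $K3$ manifold is homologous to the configuration of exceptional curves of a complex normal algebraic $K3$ surface. Thus Shimada's classification of such configurations holds with no complex structure assumed. The proof uses instantons of ranks $3$ and $5$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is the oriented smooth $4$-manifold that underlies a complex $K3$ surface. We identify $H_2(X,\Z)$ with $H^2(X,\Z)$, an even unimodular lattice of signature $(3,19)$.

A \emph{normal $K3$ surface} is a normal projective surface whose minimal resolution is a $K3$ surface. Its singular points are rational double points. They are recorded by a \emph{Dynkin type}, that is, a formal sum $R$ of diagrams $A_n$, $D_n$, $E_n$. We write $\rank(R)$ and $\disc(R)$ for the size and the determinant of the Cartan matrix.

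\medskip
A \emph{smooth configuration of type $R$} is a family of smoothly embedded oriented $2$-spheres $C_v\subset X$ of self-intersection $-2$, indexed by the vertices of $R$, with the following property. Two of the spheres meet transversally in a single positive point if their vertices are adjacent, and are disjoint otherwise. We compare three conditions on $R$.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{l@{\;:\;}l}
\Sm(R) & \parbox[t]{9.5cm}{$X$ contains a smooth configuration of type $R$.}\\
\NK(0,R) & \parbox[t]{9.5cm}{$R$ is the type of a complex normal $K3$ surface.}\\
\NK(p,\sigma,R) & \parbox[t]{9.5cm}{$R$ is the type of a normal $K3$ surface in characteristic $p$ whose resolution is supersingular with Artin invariant $\sigma$.}
\end{array}
$$
Shimada \cite[Theorem 1.8]{Sh} found all $R$ that satisfy $\NK(0,R)$. For $\rank(R)\le 19$ and $p\nmid 2\disc(R)$, he also expressed $\NK(p,\sigma,R)$ in terms of $\NK(0,R)$ \cite[Theorem 1.3]{Sh}. Plainly $\NK(0,R)$ implies $\Sm(R)$. Our main theorem is a strong converse, which removes the complex structure from his classification.

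\begin{theorem}\label{thm:main}
Let $\{C_v\}$ be a smooth configuration of type $R$ in $X$. Then there exist a complex normal $K3$ surface of type $R$, with minimal resolution $X'$ and exceptional curves $C'_v$, and a diffeomorphism $X\to X'$ that takes $[C_v]$ to $[C'_v]$ for every $v$.
\end{theorem}

Together with the results of \cite{Sh}, this gives the complete list of smooth configurations.

\begin{theorem}\label{thm:list}
For any Dynkin type $R$, the following are equivalent.
\begin{itemize}
\item[(i)] $\Sm(R)$ holds.
\item[(ii)] Some smooth configuration of type $R$ is Lagrangian for a symplectic form on $X$.
\item[(iii)] $\NK(0,R)$ holds.
\item[(iv)] $\rank(R)\le 19$, and no full subdiagram of $R$ is listed in \cite[Table 1.1]{Sh}.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:ss}
Let $r=\rank(R)\le 19$, let $p\nmid 2\disc(R)$ be a prime, and let $1\le\sigma\le 10$. Then $\NK(p,\sigma,R)$ holds if and only if $\Sm(R)$ holds and either $2\sigma<22-r$, or $2\sigma=22-r$ and $(-1)^{\sigma+1}\disc(R)$ is a non-square modulo $p$.
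\end{corollary}

\begin{corollary}\label{cor:examples}
There is no smooth configuration of type $D_7+5A_2$ or $E_7+3A_4$ in $X$.
\end{corollary}

These two types illustrate the difficulty. Their root lattices have index $3$ and $5$ in the root lattices of types $D_7+E_6+2A_2$ and $E_8+E_7+A_4$, which embed primitively in $H^2(X,\Z)$ by \cite{N2}. So they are excluded neither by the intersection form nor by any condition on divisibility by $2$.

\medskip
We derive everything from the next theorem. In a configuration of type $kA_{\ell-1}$, we number the spheres of the $j$th chain consecutively as $C_{j,1},\dots,C_{j,\ell-1}$.

\begin{theorem}\label{thm:div}
Let $(\ell;a_1,\dots,a_k)$ be one of
$$
(2;1,1,1,1),\qquad (3;1,1,1),\qquad (5;1,2).
$$
For every smooth configuration of type $kA_{\ell-1}$ in $X$, the class
\begin{equation}\label{eq:class}
\textstyle\sum_{j=1}^k a_j\sum_{i=1}^{\ell-1} i\,[C_{j,i}]
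\end{equation}
is not divisible by $\ell$ in $H^2(X,\Z)$.
\end{theorem}

For holomorphic curves this is classical; see Nikulin \cite{N1} for nodes and Barth \cite{Ba} for cusps. The closest earlier result on smooth spheres that we know is due to Ruberman \cite{Ru}, who extended to them Nikulin's bound of sixteen disjoint $(-2)$-curves. The case $\ell=2$ is a branched cover argument of the same kind, and we claim no novelty for it. The new cases are $\ell=3$ and $\ell=5$. They fail for some smooth manifolds homeomorphic to $X$ (Section~\ref{subsec:homotopy}).

For these cases we use Kronheimer's invariant \cite{K2}, which counts instantons of rank $\ell$ and equals $\pm1$ for $X$. We shrink the spheres to orbifold points. If \eqref{eq:class} were divisible by $\ell$, the orbifold would carry a flat line bundle of order $\ell$. Tensoring with it would permute the instantons freely, so their signed number would be divisible by $\ell$.

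Counting instantons on an orbifold limit of $X$ is an idea of Kronheimer \cite{K1}, and Daemi and Xie \cite{DX} studied negative spheres in higher rank. In rank $2$, the removal of twisted reducible connections by a generic metric appears in Kronheimer and Mrowka \cite{KM}, and the action of flat line bundles was used for congruences by Ruberman and Saveliev \cite{RS}.

\medskip
Section~\ref{sec:geom} deduces the other statements above from Theorem~\ref{thm:div}. Section~\ref{sec:inst} states the results from gauge theory that we quote. Theorem~\ref{thm:div} is proved in Section~\ref{sec:proof}. The last section shows that Theorem~\ref{thm:main} extends neither to homotopy $K3$ surfaces nor to semi-definite configurations.

\medskip
{\bf Conventions}

(1) $\Roots(M)$ is the set of vectors of square $-2$ in a negative-definite lattice $M$.

(2) $\|\cdot\|_q$ is the $L^q$ norm. The letter $C$ in an estimate denotes a constant independent of the parameter $\ep$.

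\section{Geometric application}\label{sec:geom}

In this section we assume Theorem~\ref{thm:div}.

\begin{proposition}\label{prop:roots}
Let $\Sigma\subset H^2(X,\Z)$ be generated by the classes of a smooth configuration, and let $M$ be its primitive closure. Then $\Roots(M)=\Roots(\Sigma)$.
\end{proposition}

\begin{proof}
Otherwise, choose a minimal root lattice $\Sigma'$ with $\Sigma\subsetneq\Sigma'\subset M$. Then $\Roots(\Sigma)$ is a maximal closed subsystem of $\Roots(\Sigma')$, of the same rank. By Borel and de Siebenthal \cite{BS}, it arises as follows. Some irreducible component of $\Roots(\Sigma')$ has an extended diagram $\alpha_0,\dots,\alpha_n$, with relation $\sum m_i\alpha_i=0$, in which a multiplicity $m_{i_0}$ is a prime $\ell$ and the $\alpha_i$ with $i\ne i_0$ belong to a fundamental system of $\Roots(\Sigma)$. After applying the Weyl group of $\Sigma$, we may suppose that these $\alpha_i$ are among the $[C_v]$.

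The sum of the $m_i\alpha_i$ with $\ell\nmid m_i$ lies in $\ell\Sigma'$. If $\ell=2$, the diagram is $\tilde D_n$, $\tilde E_6$, $\tilde E_7$ or $\tilde E_8$. In each of them there are exactly four vertices of odd multiplicity, and no two are adjacent. If $\ell>2$, the vertices with $\ell\nmid m_i$ form disjoint chains with these multiplicities:
$$
\begin{array}{ccl}
\ell=3,&\tilde E_6:&(1,2),\ (1,2),\ (1,2),\\
\ell=3,&\tilde E_7:&(1,2),\ (4,2),\ (1,2),\\
\ell=3,&\tilde E_8:&(1,2),\ (4,5),\ (4,2),\\
\ell=5,&\tilde E_8:&(1,2,3,4),\ (2,4,6,3).
\end{array}
$$
Reducing the multiplicities modulo $\ell$, we contradict Theorem~\ref{thm:div} in every case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $h\in M^\perp$ with $h^2>0$, and let $S$ be the primitive closure of $M+\Z h$. As in the proof of \cite[Proposition 2.7]{Sh}, the surjectivity of the period map gives a projective $K3$ surface $X'$ and an isometry $\phi\colon H^2(X,\Z)\to H^2(X',\Z)$ that maps $S$ onto the Picard lattice. Composing $\phi$ with reflections and a sign, we make $\phi(h)$ nef.

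The $(-2)$-curves orthogonal to $\phi(h)$ are the exceptional curves of a normal $K3$ surface, and they form a fundamental system of $\Roots(\phi(M))$ \cite[Proposition 2.4]{Sh}. By Proposition~\ref{prop:roots}, the classes $\phi([C_v])$ form another one. After further reflections the two systems coincide.

All complex $K3$ surfaces are diffeomorphic, and every isometry of $H^2(X,\Z)$ that preserves the orientation of positive $3$-planes is induced by a diffeomorphism \cite{Bo,Ma}. Hence $\phi$ or $-\phi$ is induced by a diffeomorphism. In the second case we replace $X'$ by its complex conjugate, which reverses the orientation of every curve.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list} and the corollaries]
Theorem~\ref{thm:main} gives (i)$\Rightarrow$(iii). Curves are Lagrangian for the real part of a holomorphic $2$-form, so (iii)$\Rightarrow$(ii)$\Rightarrow$(i). The equivalence of (iii) and (iv) is \cite[Theorem 1.8]{Sh}. Corollary~\ref{cor:ss} now follows from \cite[Theorem 1.3]{Sh}. The two types in Corollary~\ref{cor:examples} are listed in \cite[Table 1.1]{Sh}.
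\end{proof}

\section{The theory of instantons of higher rank}\label{sec:inst}

The material of this section comes from \cite{K2}, \cite{KN} and the books \cite{DK,Do}.

Let $\ell$ be an odd prime. Let $E$ be a Hermitian bundle of rank $\ell$ on an oriented Riemannian $4$-manifold or orbifold, with a fixed connection on $\det E$. Connections on $E$ are unitary and induce this fixed connection. Gauge transformations have determinant $1$. We write $F_A$ for the trace-free part of the curvature, and call $A$ an \emph{instanton} if $F_A^+=0$ and $\|F_A\|_2<\infty$. Over a closed base,
\begin{equation}\label{eq:energy}
\|F_A\|_2^2=8\pi^2\kappa(E)+2\|F_A^+\|_2^2,\qquad
\kappa(E):=c_2(E)-\frac{\ell-1}{2\ell}c_1(E)^2 .
\end{equation}
The number $\kappa(E)$ is the \emph{charge}.

\medskip
Let $U$ be a closed ball in $X$, and let $q\colon S^1\times U\to X$ be a submersion with $q(1,x)=x$. The holonomies along the loops $q(\cdot,x)$ form a section $\Hol_q(A)$ of $\operatorname{End}E$ over $U$. For a complex self-dual form $\omega$ supported in $U$, let $V_{q,\omega}(A)$ be the projection of $\omega\otimes\Hol_q(A)$ to $\Lambda^+\otimes\su(E)$.

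Fix a sequence $q_\alpha$ whose loops at each point are $C^1$-dense among the loops at that point. A \emph{perturbation} is a sum $V=\sum V_{q_\alpha,\omega_\alpha}$ of finite norm $\|V\|:=\sum C_\alpha\|\omega_\alpha\|_{C^m}$, where $m$ and the weights $C_\alpha$ are large. The derivatives of a holonomy are bounded by products of integrals along the loop. Since the $q_\alpha$ are submersions, the weights can therefore be chosen so that $V$ and its derivative $V'$ satisfy
\begin{equation}\label{eq:V}
\begin{gathered}
|V(A)|\le\|V\|,\qquad \|V'(A)b\|_2\le\|V\|\,\|b\|_2,\\
\|V'(A+a)b-V'(A)b\|_2\le\|V\|\,\|a\|_4\|b\|_4 .
\end{gathered}
\end{equation}

A \emph{solution} is a connection with $F_A^++V(A)=0$. For $\su(E)$-valued $1$-forms we put
$$
P_A:=d_A^++V'(A),\qquad D_A:=(d_A^*,P_A)\colon L^2_1\to L^2 .
$$
A solution is \emph{regular} if $D_A$ is surjective. On $X$ we have
\begin{equation}\label{eq:index}
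\ind D_A=4\ell\kappa(E)-4(\ell^2-1).
\end{equation}

Suppose that the index is $0$. The determinant line of the family $D_A$ has a gauge-invariant orientation. It assigns a sign $\sgn(A)=\pm1$ to each connection for which $D_A$ is invertible.

Signs are compared along a path $A_t$, $0\le t\le 1$, as follows. Choose a linear map $\psi\colon\R^n\to L^2$ and a continuous family of linear maps $\lambda_t\colon L^2\oplus\R^n\to\R^n$ such that all the operators
\begin{equation}\label{eq:border}
\widehat D_t(b,x):=\bigl(D_{A_t}b+\psi x,\ \lambda_t(b,x)\bigr)
\end{equation}
are invertible. Let $\delta(t)$ be the determinant of the map that sends $y\in\R^n$ to the $\R^n$-component of $\widehat D_t^{-1}(0,y)$. Then $\delta(t)\neq0$ exactly when $D_{A_t}$ is invertible, and $\sgn(A_0)\sgn(A_1)$ is the sign of $\delta(0)\delta(1)$.

\begin{theorem}[Kronheimer \cite{K2}]\label{thm:K}
Let $w\in H^2(X,\Z)$ satisfy $w^2=-2$. Let $E$ have $c_1=w$ and $c_2=\ell-1$, so that the index is $0$. Fix a metric on $X$ and $\eta>0$ such that no perturbation of norm $\le\eta$ has a reducible solution with $c_1=w$ and $c_2\le \ell-1$. Let $\|V\|<\eta$. Suppose that all solutions on $E$ are regular, and that there are none with $c_1=w$ and $c_2<\ell-1$. Then the solutions on $E$ form finitely many gauge equivalence classes, and the sum of their signs is $\pm1$.
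\end{theorem}

The sum is an invariant of $X$ which, up to sign, depends only on $w\bmod\ell$. Its value comes from Mukai's theory of rigid stable bundles \cite{Mu}. The choice of $w$ in that computation is immaterial. Indeed, index $0$ forces $w^2\equiv-2\bmod 2\ell$, and a primitive class of this kind is carried by a diffeomorphism to $e+nf$, where $e,f$ is a fixed hyperbolic pair and $n\equiv-1\bmod\ell$.

\medskip
Let $\Gamma\subset SU(2)$ be cyclic of order $\ell$, and let $N$ be the minimal resolution of $\C^2/\Gamma$. We give $N$ a hyperk\"ahler metric that differs from the flat one by $O(r^{-4})$, where $r$ is the radius in $\C^2$. For an instanton $B$ on $N$ or on $\C^2/\Gamma$, put
$$
\HH(B):=\{\,b\in L^4\mid \nabla_Bb\in L^2,\ d_B^*b=0,\ d_B^+b=0\,\}.
$$
Its elements are $O(r^{-3})$, and it is the tangent space of the framed moduli space. The cokernel of $(d_B^*,d_B^+)$ in $L^2$ vanishes by the Weitzenb\"ock formula, so $\dim\HH(B)$ is the index. If $B$ is a non-flat instanton on $\C^2/\Gamma$, then $\HH(B)\neq0$, because it contains the contraction of $F_B$ with $r\partial_r$.

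\begin{theorem}[Kronheimer and Nakajima \cite{KN}]\label{thm:KN}
There are line bundles $T_0,\dots,T_{\ell-1}$ on $N$ with anti-self-dual connections, such that $T_i$ has degree $\delta_{ij}$ on the $j$th exceptional curve $(1\le j<\ell)$. At infinity, the connection $B_0$ on $\bigoplus T_i$ differs by a diagonal form of size $O(r^{-3})$ from the flat connection of the regular representation of $\Gamma$.

Up to the choice of the connection on the determinant, every instanton $B$ on $N$ is given by ADHM data with dimension vectors $\mathbf v,\mathbf w\in\Z_{\ge0}^{\ell}$. Put $\mathbf u:=\mathbf w-\mathbf C\mathbf v$, where $\mathbf C$ is the Cartan matrix of $\tilde A_{\ell-1}$. Then the rank is $\sum u_i$, the first Chern class is $\sum u_ic_1(T_i)$, and
$$
\dim\HH(B)=2\,\mathbf v\cdot(\mathbf u+\mathbf w).
$$
The instantons with $\mathbf v=0$ are the direct sums of copies of the $T_i$.
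\end{theorem}

\begin{corollary}\label{cor:KN}
Let $B$ be an instanton on $N$ of rank $\ell$ and of degree $1$ on each exceptional curve. Then $\HH(B)=0$ if and only if $B\cong B_0$.
\end{corollary}

\begin{proof}
Here $\mathbf u=(1,\dots,1)$, so the dimension is $0$ exactly when $\mathbf v=0$.
\end{proof}

Now take a smooth configuration of type $kA_{\ell-1}$ in $X$. Each chain has a plumbing neighbourhood, which we identify with a neighbourhood of the exceptional curves in $N$. Collapsing the chains gives an orbifold $Y$ with $k$ points of type $\C^2/\Gamma$. Let $Y^\circ$ be its smooth part.

Let $g$ be an orbifold metric on $Y$ that is flat near the singular points. At each of them we glue in $N$, with lengths multiplied by $\ep$, using a cut-off function on the annulus $\sqrt\ep\le r\le2\sqrt\ep$. This gives metrics $g_\ep$ on $X$.

Suppose that all loops of $V$ lie in a compact subset of $Y^\circ$. Let $\ep_n\to0$, and let $A_n$ be solutions for $g_{\ep_n}$ on a fixed bundle. After passing to a subsequence, the following standard facts hold.

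\medskip
(I) Modulo gauge and away from finitely many points, $A_n$ converges on $Y^\circ$, locally in every $L^q_1$, to a solution $A$ on an orbifold bundle over $Y$. After rescaling, it converges in the same sense to instantons $B_1,\dots,B_k$ on the copies of $N$. The limits have the restricted first Chern classes.

(II) The index is additive:
$$
\ind D_{A_n}=\ind D_A+\textstyle\sum_j\dim\HH(B_j)+\nu .
$$
Here $\nu\ge0$ is a sum of positive terms. There is a term $4\ell$ for each unit of charge that concentrates at a smooth point, and a term $\dim\HH(B)$ for each non-flat instanton $B$ on $\C^2/\Gamma$ that appears at an intermediate scale.

(III) If $\nu=0$, there are no exceptional points in (I). Moreover, on each neck $\rho\ep_n\le r\le1/\rho$ there is a gauge in which $A_n$ differs from a flat connection by a form whose $L^4$ norm tends to $0$ as $n\to\infty$ and then $\rho\to\infty$.

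\medskip
The same facts hold, without the $B_j$, for a sequence of solutions on $Y$. On the support of $V$, convergence is the compactness theorem of \cite{K2}. Elsewhere the equation is unperturbed, and we refer to \cite[\S\S4.4, 7.1, 7.3]{DK} and \cite[Chapters 3--5]{Do}.

\section{Proof of the main theorems}\label{sec:proof}

It remains to prove Theorem~\ref{thm:div}. We suppose that \eqref{eq:class} is divisible by $\ell$. We form the orbifold $Y$ as above, also when $\ell=2$. It has $b_1=0$, $b^+=3$ and signature $-16+k(\ell-1)$.

\begin{lemma}\label{lem:cover}
There is a closed connected oriented smooth $4$-manifold $\tY$ with an action of $\Z/\ell$ whose quotient map is $\pi\colon\tY\to Y$. We have $\ell\ne2$. For any invariant metric, every character of $\Z/\ell$ occurs in the space $H^+(\tY,\C)$ of self-dual harmonic forms.
\end{lemma}

\begin{proof}
Let $N_j$ be a closed neighbourhood of the $j$th chain. Since $X$ is simply connected,
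$$
H^1(Y^\circ,\Z/\ell)=\ker\bigl(\textstyle\bigoplus_jH_2(N_j,\Z/\ell)\to H_2(X,\Z/\ell)\bigr).
$$
Likewise $H^1(\partial N_j,\Z/\ell)$ is the subgroup of $H_2(N_j,\Z/\ell)$ generated by $\sum_i i[C_{j,i}]$. So \eqref{eq:class} defines a cyclic covering of $Y^\circ$ whose class on $\partial N_j=S^3/\Gamma$ is $a_j$ times this generator. Adding $k$ points, we obtain $\tY$.

A generator $\gamma$ of $\Z/\ell$ acts at the $j$th fixed point with eigenvalues $\zeta^{\pm b_j}$, where $\zeta=e^{2\pi i/\ell}$ and $a_jb_j\bmod\ell$ is independent of $j$. Its Lefschetz number is $k$, and its equivariant signature is $\sum_j\cot^2(\pi b_j/\ell)$ by \cite{AS}.

If $\ell=2$, the equivariant signature is $0$, so $\tY$ has signature $2\cdot(-12)=-24$. But $\tY$ is spin, because $Y^\circ$ is spin. This contradicts Rokhlin's theorem.

For $\ell=3$ and $\ell=5$, the trace of $\gamma$ on the virtual representation $H^0-H^1+H^+$ is the mean of the Lefschetz number and the equivariant signature. It equals
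$$
\frac12\sum_j\frac1{\sin^2(\pi b_j/\ell)}=2 .
$$
Let $n_i$ be the multiplicity of $\zeta^i$ in this virtual representation. Then $n_0=4$ and $\sum n_i\zeta^i=2$, whence $n_i=2$ for all $i\neq0$. The trivial character occurs because $b^+(Y)=3$.
\end{proof}

From now on $\ell$ is $3$ or $5$.

\begin{lemma}\label{lem:metric}
There is an invariant metric on $\tY$, flat near the fixed points, for which no non-zero class in $H^2(\tY,\Q)$ is represented by an anti-self-dual form.
\end{lemma}

\begin{proof}
Consider the invariant metrics that equal a given flat metric on small balls about the fixed points. For a class $c\neq0$, those that make $c$ anti-self-dual form a closed set. By Baire's theorem it suffices to show that this set has no interior point.

Suppose that it has one. For this metric, let $\alpha$ be the harmonic form of a non-zero eigencomponent of $c$. By Lemma~\ref{lem:cover}, there is a non-zero self-dual harmonic form $\beta$ with the same eigenvalue. Vary the conformal structure by an invariant real homomorphism $\mu\colon\Lambda^-\to\Lambda^+$ supported outside the balls. The class of $\alpha$ remains anti-self-dual, so $\mu(\alpha)$ is the self-dual part of an exact form. Hence $\int\langle\mu(\alpha),\beta\rangle=0$.

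The integrand is invariant, and $\mu$ can be chosen freely on a small open set. Therefore $\alpha\otimes\bar\beta=0$ outside the balls. By unique continuation $\alpha=0$ or $\beta=0$, a contradiction.
\end{proof}

We fix this metric, and let $g$ be the induced metric on $Y$.

Next we choose the bundle. For $1\le j\le k$, put
$$
w_j:=-\sum_{i=1}^{\ell-1}\frac{i(\ell-i)}2\,[C_{j,i}].
$$
This is an integral class with $w_j\cdot C_{j,i}=1$ and $w_j^2=-(\ell^3-\ell)/12$. The orthogonal complement of the configuration is indefinite of rank at least $14$, and its discriminant group has at most three generators. So it contains a hyperbolic plane \cite[Corollary 1.13.5]{N2}, and we can choose in it a class $w_0$ with
$$
w_0^2=4\quad(\ell=3),\qquad w_0^2=18\quad(\ell=5).
$$
Then $w:=w_0+w_1+\dots+w_k$ has square $-2$. Let $E$ be the bundle of Theorem~\ref{thm:K}.

Near each chain, $E$ is isomorphic to $\bigoplus T_i$. We replace this part of $E$ by the flat orbifold bundle of the regular representation, and obtain an orbifold bundle $E_Y$ on $Y$. We fix a connection on $\det E_Y$ that agrees with the flat one near the singular points. All bundles on $Y$, or on subsets of $Y$, will have this determinant.

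\begin{lemma}\label{lem:iso}
Let $E'$ be an orbifold bundle on $Y$ with regular isotropy representations and $\kappa(E')=\kappa(E_Y)$. Then any isomorphism $E'\to E_Y$ of determinant $1$ over closed balls about the singular points extends to one over $Y$.
\end{lemma}

\begin{proof}
Since $SU(\ell)$ is $2$-connected, the only obstruction is a relative class of degree $4$ with coefficients in $\pi_3(SU(\ell))=\Z$. It is the difference of the charges.
\end{proof}

Put $e_0:=8\pi^2\ell+4\vol(Y)$. By \eqref{eq:energy}, this bounds $\|F_A\|_2^2$ for all solutions of charge at most $\kappa(E)$ on $Y$ or on $(X,g_\ep)$, provided that $\|V\|\le1$ and $\ep$ is small. Let $Z(r)$ be the complement in $Y$ of the open balls of radius $r$ about the singular points.

\begin{lemma}\label{lem:simple}
If $r_0>0$ and $\eta>0$ are small enough, then every connection over $Z(r_0)$ with $\|F_A\|_2^2\le e_0$ and $|F_A^+|\le\eta$ has irreducible pull-back to $\pi^{-1}(Z(r_0))$.
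\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $r_0\to0$ and $\eta\to0$. Each pull-back has a parallel section of the adjoint bundle of length $1$. By Uhlenbeck's theorems on compactness and removable singularities, we obtain in the limit a reducible instanton on a bundle over $\tY$. Its rational first Chern class is $\pi^*w_0$.

Let $E_1$ be a parallel subbundle, of rank $s$ with $0<s<\ell$. The class $c_1(E_1)-(s/\ell)\pi^*w_0$ is represented by an anti-self-dual form. It vanishes by Lemma~\ref{lem:metric}, and so
$$
c_1(E_1)^2=s^2w_0^2/\ell .
$$
The right side is not an integer, because $\ell\nmid w_0^2$.
\end{proof}

Fix such $r_0$ and $\eta\le1$, with $g$ and $\det E_Y$ flat on the balls of radius $2r_0$. Put $Z:=Z(r_0)$. We call a connection \emph{simple} if its pull-back to $\pi^{-1}(Z)$ is irreducible. We call a perturbation \emph{admissible} if all of its loops lie in the interior of $Z$ and lift to closed loops in $\tY$. We choose the sequence $q_\alpha$ so that its admissible members are dense among such loops.

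\begin{lemma}\label{lem:regular}
There is an admissible $V$ with $\|V\|<\eta$ for which every solution on $Y$ with $\|F_A\|_2^2\le e_0$, on any orbifold bundle, is simple and regular.
\end{lemma}

\begin{proof}
Simplicity follows from Lemma~\ref{lem:simple}. Let $A$ be a simple solution. Let $\varphi$ be orthogonal to the image of $P_A$ and to all admissible $V_{q_\alpha,\omega}(A)$. At an interior point of $Z$, the holonomies of the loops that lift act irreducibly. By Burnside's theorem they span the endomorphisms of the fibre. Hence $\varphi$ vanishes on $Z$.

Since $V'(A)b$ is supported in $Z$, we get $d_A^*\varphi=0$, and $\varphi=0$ by unique continuation. Thus the equation in the pair $(A,V)$ is transverse at simple solutions. There are countably many bundles, so the Sard--Smale theorem gives the result.
\end{proof}

We fix this $V$, and use it both on $Y$ and on $X$. Let $\MM$ be the set of gauge equivalence classes of solutions on $E_Y$. The index on $E_Y$ is $0$, by additivity and $\HH(B_0)=0$. A limit of solutions is regular and so has index $\ge0$. By (II) and (III), $\MM$ is compact, and hence finite.

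For a connection $A$ on $E_Y$, let $G_\ep(A)$ be the connection on $E$ obtained by joining $A$ to $B_0$ with the cut-off function on each annulus $\sqrt\ep\le r\le2\sqrt\ep$. Its determinant does not depend on $A$, and we take it as the fixed connection on $\det E$. The curvature of $G_\ep(A)$ on these annuli tends to $0$ in $L^2$.

\begin{lemma}\label{lem:conv}
Let $\ep_n\to0$, and let $A_n$ be solutions on $(X,g_{\ep_n})$, on a bundle with $c_1=w$ and $c_2\le\ell-1$. Then $c_2=\ell-1$. Moreover there is a class in $\MM$ such that, for any representative $A$ of it, a subsequence satisfies
$\|A_n-G_{\ep_n}(A)\|_4\to0$
after gauge transformations.
\end{lemma}

\begin{proof}
The left side of the formula in (II) is $\le0$ by \eqref{eq:index}. Every term on the right is $\ge0$, the first by Lemma~\ref{lem:regular}. So all terms vanish. Hence $c_2=\ell-1$ and $\nu=0$, and $B_j\cong B_0$ for all $j$ by Corollary~\ref{cor:KN}.

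By (III), the limit on $Y$ has regular isotropy representations and charge $\kappa(E_Y)$. By Lemma~\ref{lem:iso} it is a solution $A$ on $E_Y$. We now have gauges on the outer region, on the necks and on the inner regions, in which $A_n$ is $L^4$-close to $A$, to the flat connection and to $B_0$. On the overlaps, the transition functions approach constant matrices that commute with $\Gamma$. Such matrices are diagonal, so they extend to automorphisms of $B_0$ and can be absorbed. Patching the gauges proves the lemma.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $A_t$ be a path of connections on $E_Y$. Suppose that the operators \eqref{eq:border} are invertible on $Y$, that $\psi$ takes values supported in $Z$, and that $\lambda_t$ depends only on $b|_Z$ and $x$. Let $\widehat D_{t,\ep}$ be the operators on $X$ formed from $G_\ep(A_t)$, $\psi$ and $\lambda_t$. For small $\ep$ they are invertible, and
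\begin{equation}\label{eq:est}
\|\nabla b\|_2+\|b\|_4+|x|\le C\,\|\widehat D_{t,\ep}(b,x)\|_2 .
\end{equation}
The corresponding determinants $\delta_\ep(t)$ converge to $\delta(t)$ as $\ep\to0$.
\end{lemma}

\begin{proof}
If \eqref{eq:est} fails, there are $\ep_n\to0$, $t_n\to t$ and $(b_n,x_n)$ for which the left side is $1$ and the norm on the right tends to $0$. The norms of the forms in \eqref{eq:est} are invariant under rescaling.

A weak limit on $Y^\circ$ belongs to $L^2_1(Y)\oplus\R^n$ and is killed by $\widehat D_t$, so it is $0$. A rescaled weak limit on $N$ lies in $\HH(B_0)=0$. By Rellich's lemma, $b_n\to0$ in $L^2$ on compact subsets of $Y^\circ$ and, after rescaling, of $N$. With \eqref{eq:V}, this gives $(d^*b_n,d^+b_n)\to0$ in $L^2$.

Let $\mathrm{Rm}$ and $F$ be the curvatures of $g_{\ep_n}$ and $G_{\ep_n}(A_{t_n})$. By the Weitzenb\"ock formula,
$$
\|\nabla b_n\|_2^2\le o(1)+C\int_X(|\mathrm{Rm}|+|F|)\,|b_n|^2 .
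$$
For fixed $\rho$, the integral over the complement of the necks $\rho\ep_n\le r\le1/\rho$ tends to $0$. Since $\|b_n\|_4\le1$, the integral over the necks is at most the $L^2$ norm there of $|\mathrm{Rm}|+|F|$. This norm is arbitrarily small for large $\rho$ and $n$. So $\|\nabla b_n\|_2\to0$.

The Sobolev inequalities of $Z$ and $N$ give the uniform bound
$$
\|b\|_4\le C\bigl(\|\nabla b\|_2+\|b\|_{L^2(Z)}\bigr).
$$
Hence $\|b_n\|_4\to0$ as well, a contradiction.

The operators have index $0$, so they are invertible. By \eqref{eq:est}, the vectors $\widehat D_{t,\ep}^{-1}(0,y)$ are bounded, and their only possible weak limit on $Y$ is $\widehat D_t^{-1}(0,y)$. This proves the last assertion.
\end{proof}

\begin{proposition}\label{prop:glue}
Let $A$ run through a set of representatives of $\MM$. For small $\ep$, we have $\sum_A\sgn(G_\ep(A))=\pm1$.
\end{proposition}

\begin{proof}
We match the solutions on $E$ with the points of $\MM$. Fix a representative $A$, and put $G:=G_\ep(A)$. Apply Lemma~\ref{lem:linear} to the constant path, with no auxiliary space $\R^n$. By \eqref{eq:V}, the norm of $D_{A'}-D_G\colon L^4\to L^2$ is at most $C\|A'-G\|_4$. So there is $c>0$, independent of $\ep$, such that $D_{A'}$ is invertible and
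\begin{equation}\label{eq:near}
\|b\|_4\le C\|D_{A'}b\|_2\qquad\text{whenever }\ \|A'-G\|_4\le c .
\end{equation}

\emph{Existence.} We have $\|F_G^++V(G)\|_2\to0$. The non-linear part $Q(b)$ of the equation for $G+b$ satisfies
$$
\|Q(b)-Q(b')\|_2\le C(\|b\|_4+\|b'\|_4)\|b-b'\|_4 .
$$
Hence $b\mapsto-D_G^{-1}(0,F_G^++V(G)+Q(b))$ is a contraction of a small ball in $L^4$. By elliptic regularity, its fixed point gives a solution $A_\ep$, and $\|A_\ep-G\|_4\to0$. By \eqref{eq:near}, applied along the segment from $G$ to $A_\ep$, this solution is regular and $\sgn(A_\ep)=\sgn(G)$.

\emph{Uniqueness.} Let $A'$ be a solution with $\|A'-A_\ep\|_4$ small. Among the sections $u$ of $SU(E)$ of class $L^4_1$, choose one that minimizes the $L^4$ norm of $b:=u(A')-A_\ep$. It exists by weak compactness. Write $d$ and $P$ for the operators of $A_\ep$. Varying $u$, and using $\langle b,[b,\xi]\rangle=0$, we get
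$$
\int_X\langle|b|^2b,d\xi\rangle=0\qquad\text{for all }\xi\in L^4_1 .
$$
The connection $A_\ep+b$ is a weak solution, so $\|Pb\|_2\le C\|b\|_4^2$. Write $b=d\xi+b'$ with $\xi\in L^4_1$ and $d^*b'=0$. Gauge invariance gives $Pd\xi=0$. So $b'\in L^2_1$, and \eqref{eq:near} gives $\|b'\|_4\le C\|b\|_4^2$. Therefore
$$
\|b\|_4^4=\int_X\langle|b|^2b,b'\rangle\le C\|b\|_4^5 .
$$
Thus $A'$ is gauge equivalent to $A_\ep$ as soon as $\|A'-A_\ep\|_4<1/C$.

\emph{Counting.} By Lemma~\ref{lem:conv} and uniqueness, for small $\ep$ every solution on $E$ is equivalent to some $A_\ep$. Distinct representatives give inequivalent solutions. Otherwise the gauge transformations would subconverge on $Y^\circ$ to an equivalence between the representatives, and this would extend over the singular points.

By \eqref{eq:energy} the charge of a solution is bounded below, so Lemma~\ref{lem:conv} also shows that there is no solution with $c_2<\ell-1$ for small $\ep$. Finally, Lemma~\ref{lem:simple} excludes reducible solutions with $c_2\le\ell-1$ for all perturbations of norm $\le\eta$. So Theorem~\ref{thm:K} applies.
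\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
Let $L$ be the flat orbifold line bundle on $Y$ given by $\tY$ and a faithful character of $\Z/\ell$. Its $\ell$th power is trivial. So $E_Y\otimes L$ has the same determinant and charge as $E_Y$, and its isotropy representations are again regular. By Lemma~\ref{lem:iso}, there is an isomorphism $\tau\colon E_Y\otimes L\to E_Y$ of determinant $1$ that is constant on the balls of radius $r_0$.

Write $\tau A$ for the image of the connection $A\otimes L$. The holonomy of $L$ is trivial along every loop of $V$. Hence $\tau$ preserves the equation and conjugates $D_A$ to $D_{\tau A}$. The iterate $\tau^\ell$ is a gauge transformation, so $\tau$ generates an action of $\Z/\ell$ on $\MM$.

This action is free. Indeed, a fixed point would give a parallel isomorphism $E_Y\otimes L\to E_Y$. Its pull-back to $\pi^{-1}(Z)$ is a parallel endomorphism that transforms by a non-trivial character. It is therefore not a scalar, contrary to simplicity.

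It remains to compare the signs in an orbit. Let $A$ be a solution, and join $A$ to $\tau A$ by a segment $A_t$. An element of the kernel or the cokernel of $D_{A_t}$ that vanishes on $Z$ satisfies the unperturbed linear equation, and is $0$ by unique continuation. By the statement on cokernels, we can choose $\psi$ supported in $Z$ so that all $D_{A_t}+\psi$ are surjective. By the statement on kernels, their kernels inject into $L^2(Z)\oplus\R^n$. So we can choose $\lambda_t$ as in Lemma~\ref{lem:linear}.

Let $s$ be the sign of $\delta(0)\delta(1)$. Transporting these data by $\tau^i$ does not change the function $\delta$. By Lemma~\ref{lem:linear}, for small $\ep$,
$$
\sgn(G_\ep(\tau^{i+1}A))=s\cdot\sgn(G_\ep(\tau^iA))\qquad(0\le i<\ell).
$$
On each ball, $\tau^\ell$ is a constant diagonal matrix, which extends to an automorphism of $B_0$. So $G_\ep(\tau^\ell A)$ is gauge equivalent to $G_\ep(A)$, and $s^\ell=1$. Since $\ell$ is odd, $s=1$.

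Now take $A,\tau A,\dots,\tau^{\ell-1}A$ as the representatives of each orbit. Every orbit contributes $\pm\ell$ to the sum in Proposition~\ref{prop:glue}. That sum is $\pm1$, and we have a contradiction.
\end{proof}

\section{Concluding remarks}

\subsection{Homotopy $K3$ surfaces}\label{subsec:homotopy}
Take an elliptic $K3$ surface with a fibre of type $\tilde E_6$ if $\ell=3$, or of type $\tilde E_8$ if $\ell=5$. Perform a logarithmic transformation of multiplicity $\ell$ at a smooth fibre. The result is homotopy equivalent to $X$ by Kodaira \cite{Ko}, and hence homeomorphic to $X$ by Freedman \cite{Fr}.

Its fibre class is divisible by $\ell$. By the table in Section~\ref{sec:geom}, the components of the singular fibre whose multiplicity is prime to $\ell$ form a configuration for which \eqref{eq:class} is divisible by $\ell$. So Theorems~\ref{thm:main} and~\ref{thm:div} depend on the smooth structure of $X$, and their analogues for locally flat spheres are false.

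\subsection{Semi-definite configurations}
The restriction to definite diagrams in Theorem~\ref{thm:main} is also necessary. View $X$ as the resolution of $(\R^4/\Z^4)/\{\pm1\}$. The tori
$$
\{x_3=x_4=0\}\quad\text{and}\quad\{x_2=0,\ x_4=1/2\}
$$
are disjoint, and each contains four fixed points. We resolve these points using local complex structures, compatible with the orientation, in which the tori are complex. This gives two disjoint smooth configurations of type $\tilde D_4$ in $X$. Their isotropic classes are orthogonal and linearly independent. By the Hodge index theorem, no complex structure makes both classes algebraic.

\end{document}
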